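\documentclass[12pt,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,bbm,enumitem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\abs}[1]{\left\lvert#1\right\rvert}
\newcommand{\norm}[1]{\left\lVert#1\right\rVert}
\newcommand{\XX}{\mathbb{X}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\NN}{\mathbb{N}}
\newcommand{\RR}{\mathcal{R}}
\newcommand{\Ind}{\mathbbm{1}}
\newcommand{\tr}{\mathsf{T}}
\newcommand{\Id}{\operatorname{Id}}

\begin{document}
\title[Existence of conditional bases]{Existence of conditional bases in non-nuclear Fr\'echet spaces and in quasi-Banach spaces}
\author{Claude}
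\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a Fr\'echet space with a basis is nuclear if and only if all its bases are unconditional. The direct implication is the Dynin--Mityagin theorem. The converse is a conjecture that goes back to Pe{\l}czy\'nski and Singer and to Wojty\'nski, who established it for Banach spaces and for countably Hilbert spaces, respectively. We also prove that every infinite-dimensional quasi-Banach space with a basis has a conditional basis. Both results come from iterating a change of basis along a dyadic tree. This produces finite-dimensional bases whose conditionality grows like a power of the dimension and whose partial sums can be controlled in many seminorms at once.
\end{abstract}
\maketitle

\section{Introduction}\noindent
The question of which spaces have a conditional basis is among the oldest in basis theory. Babenko \cite{Babenko} found such a basis in Hilbert space in 1948, and in 1964 Pe{\l}czy\'nski and Singer \cite{PS} did so in every infinite-dimensional Banach space with a basis. Outside the class of Banach spaces the picture changes, since Dynin and Mityagin \cite{DM} had discovered that nuclearity rules out conditional bases. Wojty\'nski \cite{Woj} then obtained two partial converses to their theorem. We collect these results in one statement.

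\begin{theorem}\label{thm:known}
Let $\XX$ be an infinite-dimensional Fr\'echet space with a basis.
\begin{enumerate}[label=(\alph*)]
\item If $\XX$ is nuclear, every basis of $\XX$ is absolute, hence unconditional \cite{DM}.
\item If $\XX$ is a Banach space, it has a conditional basis \cite{PS}.
\item If $\XX$ is not nuclear, it has a basis that is not absolute. If, in addition, its topology is given by Hilbertian seminorms, it has a conditional basis \cite{Woj}.
\end{enumerate}
\end{theorem}

Theorem~\ref{thm:known} suggests that nuclearity is the only obstruction to the existence of conditional bases. This conjecture is stated in \cite{Woj} and goes back to \cite{PS}. To the best of our knowledge it has remained open. Our main result confirms it.

\begin{theorem}\label{thm:A}
Every non-nuclear Fr\'echet space with a basis has a conditional basis.
\end{theorem}

One can also leave the class of Banach spaces by giving up local convexity instead of local boundedness. Conditional bases are known in particular quasi-Banach spaces, such as $\ell_p$ for $0<p<1$ (see \cite{AABW2021,AABeW}), but we are not aware of a general existence theorem. The same construction provides one.

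\begin{theorem}\label{thm:B}
Every infinite-dimensional quasi-Banach space with a basis has a continuum of mutually non-equivalent normalized conditional bases.
\end{theorem}

Let us explain the difficulty in Theorem~\ref{thm:A}. A non-nuclear Fr\'echet space need not contain an infinite-dimensional Banach space. All that the failure of nuclearity provides is a supply of $N$-dimensional blocks on which many seminorms agree up to a power of $N$. The space given by the norms $(\sum_j j^{-2/k}\abs{x_j}^2)^{1/2}$, $k\in\NN$, is a typical example. To overcome this loss we need bases of the blocks whose conditionality also grows like a power of $N$. Their partial sums must be controlled in all the seminorms simultaneously, although different seminorms may have different geometries. For Hilbertian seminorms, weighted trigonometric systems have the required growth (see \cite{Babenko,GW}), but they do not adapt to general seminorms.

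Our substitute resembles a construction from greedy approximation. The DKK-method, introduced by Dilworth, Kalton and Kutzarova \cite{DKK} and developed in \cite{AADK}, splits a symmetric sequence space into block averages and vectors with mean zero on each block. It keeps the second part and puts another basis in place of the averages. Albiac, Ansorena, Bello and Wojtaszczyk \cite{AABeW} carried the method beyond Banach spaces. They showed that the ambient space may be nonlocally convex, as long as the averages are taken in a locally convex symmetric space whose fundamental function has the upper and lower regularity properties, and they fed the construction with the difference system. We apply a similar substitution, with a damped difference system, at every node of a dyadic tree. One of the two regularity properties turns out to be enough, and only along a fixed proportion of the levels of the tree.

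Section~\ref{sec:DKK} contains the finite-dimensional construction. In Section~\ref{sec:rigid} we show that a space without conditional bases has the symmetry that our construction requires. The idea of deriving symmetry from perturbations of a basis is due to Pe{\l}czy\'nski and Singer \cite{PS}. In Section~\ref{sec:Frechet} we prove Theorem~\ref{thm:A}. The strategy of planting finite-dimensional conditional bases on suitable blocks goes back to Wojty\'nski \cite{Woj}. The new step is a selection, by means of Mazur's lemma, of levels of the tree that suit all the seminorms. Section~\ref{sec:QB} is devoted to Theorem~\ref{thm:B}.

\subsection{Terminology}
The letter $\XX$ stands for an infinite-dimensional Fr\'echet or quasi-Banach space over the real or complex field $\FF$. Its topology is given by a nondecreasing sequence $(\norm{\cdot}_k)_{k=1}^\infty$ of $p$-seminorms for some $0<p\le1$. For Fr\'echet spaces we take $p=1$. For quasi-Banach spaces we take a constant sequence, by the Aoki--Rolewicz theorem. A set $\mathcal T$ of operators on $\XX$ is \emph{equicontinuous} if for every $k$ there are $l$ and $C$ such that $\norm{Tx}_k\le C\norm{x}_l$ for all $T\in\mathcal T$ and $x\in\XX$. Finite sets of continuous operators are equicontinuous, and so are sums and products of two equicontinuous sets.

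A Fr\'echet space is \emph{nuclear} if for every $k$ there are $l$, a summable sequence $(c_j)$ of nonnegative numbers, and functionals $g_j$ with $\abs{g_j}\le\norm{\cdot}_l$ such that $\norm{x}_k\le\sum_j c_j\abs{g_j(x)}$ for all $x$ (see \cite{Pietsch}).

By a \emph{basis} we mean a Schauder basis $(u_j)_{j=1}^\infty$, and we write $(u_j^*)_{j=1}^\infty$ for its coordinate functionals. The basis is \emph{unconditional} if all expansions converge unconditionally, and \emph{conditional} otherwise. It is \emph{absolute} if $\sum_j\abs{u_j^*(x)}\norm{u_j}_k<\infty$ for all $x$ and $k$. We use two standard facts (see \cite{Jarchow,Rolewicz,AABW2021}).
\begin{itemize}[leftmargin=*]
\item A biorthogonal system with dense linear span and continuous functionals is a basis if and only if its partial sum projections are equicontinuous.
\item A basis is unconditional if and only if its coordinate projections onto finite sets are equicontinuous. In that case so are the multipliers $x\mapsto\sum_{j\le m}\lambda_ju_j^*(x)u_j$, where $m\in\NN$ and $\abs{\lambda_j}\le1$.
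\end{itemize}
Whenever we fix an unconditional basis $(u_j)$, we pass to equivalent seminorms for which these multipliers are contractions.

For a finite set $A\subseteq\NN$ we put $\Ind_A=\sum_{j\in A}u_j$ and $\XX_A=\operatorname{span}(u_j\colon j\in A)$, and we denote by $S_A$ the coordinate projection onto $\XX_A$. We identify $\XX_A$ with $\FF^{\abs A}$. A matrix $V$ acting on $\XX_A$ is identified with the operator $VS_A$ on $\XX$.

We write $y^*\otimes y$ for the operator $x\mapsto y^*(x)y$. We call it \emph{elementary} if there are disjoint finite sets $A$ and $B$ with $y^*\in\operatorname{span}(u_j^*\colon j\in A)$ and $y\in\XX_B$. Its \emph{support} is the smallest such union $A\cup B$. A \emph{disjoint sum} is a finite, possibly empty, sum of elementary operators with pairwise disjoint supports. The same terms apply to matrices.

\section{A change of basis along a dyadic tree}\label{sec:DKK}\noindent
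Let $P_\sigma$ be the averaging projection associated with a partition $\sigma$ of a finite set of coordinates, and let $Q_\sigma=\Id-P_\sigma$. In finite dimensions, the DKK-method replaces the unit vector system with its image under $Q_\sigma+VP_\sigma$, where $V$ is an automorphism of the range of $P_\sigma$. Our substitution has the same form, with two blocks of equal size. If $v^-$ and $v^+$ are their indicator vectors, we let $V$ send $(v^-,v^+)$ to $(v^-+\eta v^+,v^+)$. For $\eta=-1$ this is a two-dimensional difference system.

Fix $L\in\NN$, a set of levels $\Omega\subseteq\{2,\dots,L\}$, and $\eta\in[-1/2,1/2]$. Put $\eta_s=\eta$ if $s\in\Omega$, and $\eta_s=0$ otherwise. Let $\Ind$ denote a column of ones of the appropriate length, and let $E_s=2^{-s}\Ind\Ind^\tr$ be the averaging matrix of order $2^s$. Starting from $T_0=(1)$, we define
\[
U_s=\begin{pmatrix}\Id&0\\ \eta_sE_{s-1}&\Id\end{pmatrix},\qquad
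T_s=U_s\begin{pmatrix}T_{s-1}&0\\0&T_{s-1}\end{pmatrix},\qquad 1\le s\le L.
\]
Thus $U_s$ is the substitution described above, and $U_s^{-1}$ is obtained by changing the sign of $\eta_s$. We set $T=T[L,\Omega,\eta]=T_L$.

The columns of $T$ form a basis of $\FF^{2^L}$. Its partial sum projections are the matrices $TP_mT^{-1}$, where $P_m$ is the projection onto the first $m$ coordinates. Let $z=(1,-1,\dots,1,-1)^\tr$, and let $D$ be the diagonal matrix with diagonal $z$. Then
\[
M=M[L,\Omega,\eta]=TDT^{-1}
\]
changes the sign of every other vector of the new basis. Our first estimate shows that $M$ is large.

\begin{lemma}\label{lem:large}
There is $x\in\{\Ind,z\}$ such that
\[
\sum_{j=1}^{2^L}\abs{(Mx)_j}\ge 2^L\left(1+\frac{\abs\eta}{2}\right)^{\abs\Omega}.
\]
\end{lemma}

\begin{proof}
We have $T_1=\Id$. For $s\ge1$, the matrix $E_s$ annihilates the alternating vector from both sides. By induction, $Tz=z$ and $z^\tr T=z^\tr$. Hence
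\[
\Ind^\tr Mz=\Ind^\tr T\Ind,\qquad z^\tr M\Ind=\Ind^\tr T^{-1}\Ind.
\]
Since $E_s\Ind=\Ind$ and $\Ind^\tr E_s=\Ind^\tr$, we also have $\Ind^\tr T_s^{\pm1}\Ind=(2\pm\eta_s)\Ind^\tr T_{s-1}^{\pm1}\Ind$. So the two numbers above equal $2^L(1+\eta/2)^{\abs\Omega}$ and $2^L(1-\eta/2)^{\abs\Omega}$, respectively.
\end{proof}

In contrast, the partial sum projections are built from rank-one matrices that are easy to estimate in any symmetric norm.

\begin{definition}
An elementary matrix is of \emph{type} $(s',s)$ if its nonzero entries lie in at most $2^{s'}$ columns and at most $2^s$ rows, and have modulus at most $2^{-\max\{s',s\}}$.
\end{definition}

\begin{proposition}\label{prop:tree}
For each $1\le m\le2^L$ we have
\begin{equation}\label{eq:tree}
TP_mT^{-1}=P_m+\sum_{d=0}^L\left((1+\eta)^dK_d^++(1-\eta)^dK_d^-\right),
\end{equation}
where $K_d^+$ and $K_d^-$ are disjoint sums with the following properties.
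\begin{enumerate}[label=(\roman*)]
\item Each summand of $K_d^+$ is of some type $(s',s)$ with $0\le s'\le s\le L$ and $\abs{\Omega\cap(s',s]}\ge d$.
\item Each summand of $K_d^-$ is of some type $(s',s)$ with $0\le s\le s'\le L$ and $\abs{\Omega\cap(s,s']}\ge d$.
\end{enumerate}
\end{proposition}

\begin{proof}
For $0\le s\le L$, let $I_s$ be the dyadic subinterval of $\{1,\dots,2^L\}$ of length $2^s$ that contains $m$. Put $J_0=I_0$ and $J_s=I_s\setminus I_{s-1}$. We call $s\ge1$ a \emph{right step} if $J_s$ lies to the right of $I_{s-1}$, and a \emph{left step} otherwise. We regard $0$ as a left step. Then $P_m$ is the projection onto the union of the sets $J_s$ with $s$ a left step.

Let $\Pi_s$ be the conjugate by $T_s$ of the restriction of $P_m$ to $\FF^{I_s}$. Consider the row, the column and the number
\[
q_s=\Ind^\tr\Pi_s,\qquad r_s=(\Id-\Pi_s)\Ind,\qquad a_s=2^{-s}\Ind^\tr\Pi_s\Ind.
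\]
We have $\Pi_0=q_0=a_0=1$, $r_0=0$, and $2^{-s}\Ind^\tr r_s=1-a_s$.

If $s$ is a right step, then $\Pi_s=U_s(\Pi_{s-1}\oplus0)U_s^{-1}$. Multiplying out gives
\begin{gather*}
\Pi_s=\begin{pmatrix}\Pi_{s-1}&0\\ \eta_s2^{1-s}\Ind q_{s-1}&0\end{pmatrix},\qquad
r_s=\begin{pmatrix}r_{s-1}\\(1-\eta_sa_{s-1})\Ind\end{pmatrix},\\
q_s=\big((1+\eta_s)q_{s-1},\,0\big),\qquad a_s=\frac{1+\eta_s}{2}\,a_{s-1}.
\end{gather*}
If $s\ge1$ is a left step, then $\Pi_s=U_s(\Id\oplus\Pi_{s-1})U_s^{-1}$, and
\begin{gather*}
\Pi_s=\begin{pmatrix}\Id&0\\ \eta_s2^{1-s}r_{s-1}\Ind^\tr&\Pi_{s-1}\end{pmatrix},\qquad
r_s=\begin{pmatrix}0\\(1-\eta_s)r_{s-1}\end{pmatrix},\\
q_s=\big((1+\eta_s(1-a_{s-1}))\Ind^\tr,\,q_{s-1}\big),\qquad 1-a_s=\frac{1-\eta_s}{2}(1-a_{s-1}).
\end{gather*}
In particular, $0\le a_s\le1$ for all $s$. Extending rows and columns by zero, we obtain
\begin{equation}\label{eq:twosums}
TP_mT^{-1}-P_m=\sum_{\substack{s\in\Omega\\ s\text{ right}}}\eta2^{1-s}\Ind_{J_s}q_{s-1}
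+\sum_{\substack{s\in\Omega\\ s\text{ left}}}\eta2^{1-s}r_{s-1}\Ind_{J_s}^\tr.
\end{equation}

Put $b_0=1$. Put $b_t=1+\eta_t(1-a_{t-1})$ if $t\ge1$ is a left step, and $b_t=1-\eta_ta_{t-1}$ if $t$ is a right step. Then $\abs{b_t}\le3/2$. For $t<s$, the recursions give the following values on $J_t$.
\begin{itemize}[leftmargin=*]
\item If $t$ is a left step, then $r_{s-1}=0$ and $q_{s-1}=b_t(1+\eta)^d$, where $d$ is the number of right steps in $\Omega\cap(t,s)$.
\item If $t$ is a right step, then $q_{s-1}=0$ and $r_{s-1}=b_t(1-\eta)^d$, where $d$ is the number of left steps in $\Omega\cap(t,s)$.
\end{itemize}

To treat the first sum in \eqref{eq:twosums}, let $t_1<\dots<t_\nu$ be the right steps in $\Omega$, and put $t_0=-1$. Let $g_i$ be the row that equals $b_t$ on $J_t$ for each left step $t\in(t_{i-1},t_i)$, and vanishes elsewhere. These rows are disjointly supported, $g_i$ is supported in $I_{t_i-1}$, and
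\[
q_{t_h-1}=\sum_{i=1}^h(1+\eta)^{h-i}g_i,\qquad 1\le h\le\nu.
\]
So the first sum equals $\sum_d(1+\eta)^dK_d^+$, where
\[
K_d^+=\sum_{i=1}^{\nu-d}\eta\,2^{1-t_{i+d}}\,\Ind_{J_{t_{i+d}}}\,g_i.
\]
This is a disjoint sum. Its $i$th summand is of type $(t_i-1,t_{i+d}-1)$, and the interval $(t_i-1,t_{i+d}-1]$ contains the $d$ elements $t_i,\dots,t_{i+d-1}$ of $\Omega$.

For the second sum, let now $t_1<\dots<t_\nu$ be the left steps in $\Omega$. Let $c_i$ be the column that equals $b_t$ on $J_t$ for each right step $t\in(t_{i-1},t_i)$, and vanishes elsewhere. In the same way, the second sum equals $\sum_d(1-\eta)^dK_d^-$, where
\[
K_d^-=\sum_{i=1}^{\nu-d}\eta\,2^{1-t_{i+d}}\,c_i\,\Ind_{J_{t_{i+d}}}^\tr.
\]
This is a disjoint sum whose $i$th summand is of type $(t_{i+d}-1,t_i-1)$, so (ii) holds as well.
\end{proof}

\section{Equicontinuity in spaces without conditional bases}\label{sec:rigid}\noindent
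Throughout this section we assume that $\XX$ has a basis $(u_j)_{j=1}^\infty$ and that \emph{every basis of $\XX$ is unconditional}. Our aim is to show that, under this assumption, it suffices to estimate the summands in Proposition~\ref{prop:tree} one at a time. We begin with a gluing lemma.

\begin{lemma}\label{lem:glue}
Let $(\sigma_n)_{n=1}^\infty$ be pairwise disjoint finite subsets of $\NN$, and let $(e_j)_{j\in\sigma_n}$ be a basis of $\XX_{\sigma_n}$ for each $n$. Suppose that the partial sum projections of all these bases form an equicontinuous set. Put $e_j=u_j$ for the remaining indices. Then $(e_j)_{j\in\NN}$ is an unconditional basis of $\XX$.
\end{lemma}

\begin{proof}
The system has dense span and continuous biorthogonal functionals. Enumerate it so that each $\sigma_n$ occupies consecutive places and keeps its order. Every partial sum projection is then of the form $S_A$ or $S_A+\Pi$, where $A$ is finite and $\Pi$ is a partial sum projection of one of the blocks. So the system is a basis, and it is unconditional by assumption.
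\end{proof}

\begin{lemma}\label{lem:sums}
If $\RR$ is an equicontinuous set of elementary operators, then the set of all disjoint sums of members of $\RR$ is equicontinuous.
\end{lemma}

\begin{proof}
Suppose not. Then there is $k$ such that no estimate $\norm{Kx}_k\le C\norm x_l$ holds for all disjoint sums $K$. Given a finite set $F$, at most $\abs F$ summands of a disjoint sum have supports that meet $F$, and the sums of at most $\abs F$ members of $\RR$ are equicontinuous. So no such estimate holds for the disjoint sums that avoid $F$ either. We can therefore choose recursively disjoint sums $K_l$ with mutually disjoint supports, and vectors $x_l$, such that
\begin{equation}\label{eq:bad}
\norm{K_lx_l}_k>l\norm{x_l}_l,\qquad l\in\NN.
\end{equation}

List the nonzero summands of all the operators $K_l$ as $R_n=y_n^*\otimes y_n$, $n\in\NN$. Let $\sigma_n$ be the support of $R_n$, and let $A_n\subseteq\sigma_n$ be the support of $y_n^*$. For every $B\subseteq\sigma_n$ we have $R_nS_BR_n=0$. Hence the vectors $e_j=(\Id+R_n)u_j$, $j\in\sigma_n$, form a basis of $\XX_{\sigma_n}$ whose coordinate projection onto $B$ is
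\[
(\Id+R_n)S_B(\Id-R_n)=S_B+R_nS_B-S_BR_n.
\]
These operators are equicontinuous, so Lemma~\ref{lem:glue} applies. For $B=A_n$ the projection is $S_{A_n}+R_n$. Thus each $K_l$ is the difference of a coordinate projection of $(e_j)$ and a coordinate projection of $(u_j)$. Both bases are unconditional, which contradicts \eqref{eq:bad}.
\end{proof}

The first consequence of Lemma~\ref{lem:sums} is symmetry. A permutation $\pi$ of a finite set $\sigma$ acts on $\XX$ by $\pi x=\sum_{j\in\sigma}u_j^*(x)u_{\pi(j)}$.

\begin{lemma}\label{lem:perm}
Let $(\sigma_n)_{n=1}^\infty$ be finite subsets of $\NN$. Suppose that the operators $u_i^*\otimes u_j$, where $i\ne j$ belong to a common $\sigma_n$, are equicontinuous. Then the permutations of the sets $\sigma_n$, $n\in\NN$, are equicontinuous.
\end{lemma}

\begin{proof}
Every permutation of a finite set is a product of two involutions. An involution $\pi$ with set of fixed points $F$ acts as
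\[
S_F+\sum_{j<\pi(j)}u_j^*\otimes u_{\pi(j)}+\sum_{j>\pi(j)}u_j^*\otimes u_{\pi(j)}.
\]
Both sums are disjoint, so Lemma~\ref{lem:sums} applies.
\end{proof}

The second consequence is the criterion that we will use to reach a contradiction in both main proofs.

\begin{proposition}\label{prop:criterion}
Let $(\sigma_n)_{n=1}^\infty$ be pairwise disjoint sets with $\abs{\sigma_n}=2^{L_n}$. Let $\Omega_n\subseteq\{2,\dots,L_n\}$, $\eta_n\in[-1/2,1/2]$ and $0<\rho<1$. Let $T[L_n,\Omega_n,\eta_n]$ act on $\XX_{\sigma_n}$, and let $\RR$ consist of all the operators
\[
\rho^{-d}(1\pm\eta_n)^dR,
\]
where $R$ is a summand of $K_d^\pm$ in one of the decompositions \eqref{eq:tree} for $T[L_n,\Omega_n,\eta_n]$, $n\in\NN$. If $\RR$ is equicontinuous, so are the operators $M[L_n,\Omega_n,\eta_n]$, $n\in\NN$.
\end{proposition}

\begin{proof}
Given $k$, Lemma~\ref{lem:sums} provides $l$ and $C$ such that $\norm{Kx}_k\le C\norm x_l$ for all disjoint sums $K$ of members of $\RR$. By \eqref{eq:tree}, each of our matrices $T$ satisfies
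\[
\norm{(TP_mT^{-1}-P_m)x}_k^p\le2C^p\sum_{d=0}^\infty\rho^{dp}\norm x_l^p
\]
for all $m$ and $x$. By Lemma~\ref{lem:glue}, the columns of these matrices are part of an unconditional basis of $\XX$. The operators $M[L_n,\Omega_n,\eta_n]$ are multipliers for that basis with entries in $\{-1,0,1\}$.
\end{proof}

\section{Fr\'echet spaces with conditional bases}\label{sec:Frechet}\noindent
In this section we prove Theorem~\ref{thm:A}. Non-nuclearity enters only through the next lemma.

\begin{lemma}\label{lem:blocks}
Let $(u_j)$ be an unconditional basis of a non-nuclear Fr\'echet space. After discarding finitely many seminorms and rescaling the basis, there are pairwise disjoint sets $(\sigma_n)_{n=1}^\infty$ with $\abs{\sigma_n}=2^{L_n}$ and $L_n\ge n$ such that
\begin{equation}\label{eq:blocks}
\norm{u_j}_1=1,\qquad\norm{u_j}_k\le2\norm{u_i}_k,\qquad\norm{u_j}_k\le2^{3L_n}
\end{equation}
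whenever $i,j\in\sigma_n$ and $k\le n$.
\end{lemma}

\begin{proof}
Put $w_k(j)=\norm{u_j}_k$. We have $w_l(j)\abs{u_j^*(x)}\le\norm x_l$ and, for $k\le l$,
\[
\norm x_k\le\sum_{j\colon w_k(j)>0}\frac{w_k(j)}{w_l(j)}\,w_l(j)\abs{u_j^*(x)}.
\]
As the space is not nuclear, there is $k$ such that $\sum_{j\colon w_k(j)>0}w_k(j)/w_l(j)$ diverges for every $l\ge k$. We may assume that $k=1$, and that $w_1=1$ on the set $J=\{j\colon w_1(j)>0\}$.

Suppose that $\sigma_1,\dots,\sigma_{n-1}$ have been chosen, and let $J'$ be the complement of their union in $J$. For $t\in\NN$ put $A_t=\{j\in J'\colon w_n(j)<2^t\}$. Since
\[
\infty=\sum_{j\in J'}\frac1{w_n(j)}\le\sum_{t=1}^\infty2^{1-t}\abs{A_t},
\]
we have $\abs{A_t}>2^{t/2}$ for infinitely many $t$. Classify the elements $j$ of $A_t$ according to the $n$-tuple $(\lfloor\log_2w_k(j)\rfloor)_{k=1}^n$. There are at most $t^n$ classes. So we can choose $t\ge3n$ for which some class has at least $2^{\lceil t/3\rceil}$ elements. We put $L_n=\lceil t/3\rceil$ and take $\sigma_n$ inside that class.
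\end{proof}

Next we choose the levels of the tree. Proposition~\ref{prop:tree} calls for upper regularity of the fundamental function along $\Omega$ if $\eta>0$, and for lower regularity if $\eta<0$. For a single symmetric norm, one of the two holds along half of the levels. The good levels may, however, change from one norm to the next. We get around this by inserting geometric means between the fundamental functions. In the next lemma, $f_{k,n}(s)$ should be thought of as the logarithm of the $k$th fundamental function of the $n$th block at $2^s$.

\begin{lemma}\label{lem:levels}
Let $(L_n)_{n=1}^\infty$ be positive integers tending to infinity. For $k,n\in\NN$, let $f_{k,n}$ be a real function on $\{0,\dots,L_n\}$ such that
\[
f_{k,n}\le f_{k+1,n}\qquad\text{and}\qquad0\le f_{k,n}(s)-f_{k,n}(s-1)\le1,\quad1\le s\le L_n.
\]
After passing to a subsequence in $n$ and relabelling, there are integers $l(k)$, sets $\Omega_n\subseteq\{2,\dots,L_n\}$ with $\abs{\Omega_n}\ge L_n/3$, and pairs $(\alpha_n,\beta_n)\in\{(1/3,0),(0,1/3)\}$ such that
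\begin{align}
f_{k,n}(t)-f_{l(k),n}(s)&\le t-s-\alpha_n\abs{\Omega_n\cap(s,t]},\label{eq:URP}\\
f_{k,n}(s)-f_{l(k),n}(t)&\le-\beta_n\abs{\Omega_n\cap(s,t]}\label{eq:LRP}
\end{align}
whenever $k\le n$ and $0\le s\le t\le L_n$.
\end{lemma}

\begin{proof}
Write $\Delta f(s)=f(s)-f(s-1)$. By a diagonal argument we may assume that the limits
\[
\langle\delta_j,\delta_k\rangle=\lim_n\frac1{L_n}\sum_{s=1}^{L_n}\Delta f_{j,n}(s)\,\Delta f_{k,n}(s),\qquad j,k\in\NN,
\]
exist. They define a semi-inner product on the real space $c_{00}$, for which the unit vectors $\delta_j$ have norm at most one. In the associated Hilbert space, $(\delta_j)$ has a weakly convergent subsequence. By Mazur's lemma there are convex combinations $\xi_k$ of $\{\delta_j\colon j\ge k\}$ such that $\norm{\xi_{k+1}-\xi_k}<2^{-k}/48$ for all $k$. Put $l(k)=\max\{j\colon\xi_k(j)\ne0\}$ and $F_{k,n}=\sum_j\xi_k(j)f_{j,n}$. Then
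\begin{equation}\label{eq:sandwich}
f_{k,n}\le F_{k,n}\le f_{l(k),n},\qquad0\le\Delta F_{k,n}\le1.
\end{equation}

By the Cauchy--Schwarz inequality, we can pass to a further subsequence so that $L_n\ge5$ and
\[
\frac1{L_n}\sum_{s=1}^{L_n}\abs{\Delta F_{k+1,n}(s)-\Delta F_{k,n}(s)}\le\frac{2^{-k}}{48},\qquad k<n.
\]
Adding these inequalities, we see that
\[
\max_{k\le n}\abs{\Delta F_{k,n}(s)-\Delta F_{1,n}(s)}\le\frac16
\]
for all but at most $L_n/8$ values of $s$. So this holds for at least $7L_n/8-1\ge2L_n/3$ values $s\ge2$.

If $\Delta F_{1,n}(s)\le1/2$ for at least half of these values, we let $\Omega_n$ be the set of those values and put $(\alpha_n,\beta_n)=(1/3,0)$. Otherwise, we let $\Omega_n$ consist of the remaining ones and put $(\alpha_n,\beta_n)=(0,1/3)$. In both cases $\abs{\Omega_n}\ge L_n/3$, and
\[
\beta_n\le\Delta F_{k,n}(s)\le1-\alpha_n,\qquad s\in\Omega_n,\ k\le n.
\]
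Hence, for $s\le t$ and $k\le n$,
\[
\beta_n\abs{\Omega_n\cap(s,t]}\le F_{k,n}(t)-F_{k,n}(s)\le t-s-\alpha_n\abs{\Omega_n\cap(s,t]}.
\]
Together with \eqref{eq:sandwich}, this gives \eqref{eq:URP} and \eqref{eq:LRP}.
\end{proof}

We can now assemble the proof of the main result.

\begin{proof}[Proof of Theorem~\ref{thm:A}]
Suppose that $\XX$ is a non-nuclear Fr\'echet space with a basis $(u_j)$, and that all its bases are unconditional. Let $(\sigma_n)$ and $(L_n)$ be as in Lemma~\ref{lem:blocks}, and write $\XX_n=\XX_{\sigma_n}$. The conclusions of that lemma survive when we pass to a subsequence of the blocks and relabel.

\medskip\noindent\textbf{Step 1: symmetric norms on the blocks.}
Let $i\ne j$ belong to $\sigma_n$. If $n\ge k$, then \eqref{eq:blocks} gives $\norm{u_i^*(x)u_j}_k\le2\norm x_k$. For each $k$, this leaves out only finitely many of the operators $u_i^*\otimes u_j$, so they are equicontinuous. For $x\in\XX_n$ and $k\in\NN$ we put
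\[
\abs x_k=\max\{\norm{\pi x}_k\colon\pi\text{ a permutation of }\sigma_n\}.
\]
These are symmetric lattice norms on $\XX_n$, nondecreasing in $k$. By Lemma~\ref{lem:perm}, for each $k$ there are $k'$ and $C_k$ such that
\begin{equation}\label{eq:equiv}
\norm x_k\le\abs x_k\le C_k\norm x_{k'},\qquad x\in\XX_n,\ n\in\NN.
\end{equation}

For $0\le s\le L_n$, define $f_{k,n}(s)=\log_2\abs{\Ind_A}_k$, where $A$ is any subset of $\sigma_n$ with $2^s$ elements. By monotonicity and the triangle inequality, these functions satisfy the hypotheses of Lemma~\ref{lem:levels}. By \eqref{eq:blocks},
\begin{equation}\label{eq:range}
0\le f_{k,n}(L_n)\le4L_n,\qquad k\le n.
\end{equation}
Let $x\in\XX_n$ and let $A\subseteq\sigma_n$ have $2^s$ elements. The average of $\sum_{j\in A}\abs{x_j}u_j$ over the permutations of $A$ is $2^{-s}(\sum_{j\in A}\abs{x_j})\Ind_A$. Therefore
\begin{equation}\label{eq:average}
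\sum_{j\in A}\abs{x_j}\le2^{s-f_{l,n}(s)}\abs x_l,\qquad l\in\NN.
\end{equation}
Consequently, an elementary matrix $R$ of type $(s',s)$ on $\XX_n$, with $s',s\le L_n$, satisfies
\begin{equation}\label{eq:piece}
\abs{Rx}_k\le2^{f_{k,n}(s)-f_{l,n}(s')+s'-\max\{s',s\}}\abs x_l,\qquad k,l\in\NN.
\end{equation}

\medskip\noindent\textbf{Step 2: the partial sums.}
Apply Lemma~\ref{lem:levels}. Put $\eta_n=1/8$ if $\alpha_n=1/3$, and $\eta_n=-1/8$ if $\beta_n=1/3$. Put $\rho=9/10$. Since $2^{1/3}>5/4$, in both cases we have
\[
(1+\eta_n)2^{-\alpha_n}\le\rho,\qquad(1-\eta_n)2^{-\beta_n}\le\rho.
\]
Consider the decompositions \eqref{eq:tree} for $T[L_n,\Omega_n,\eta_n]$, and let $k\le n$. If $R$ is a summand of $K_d^+$, then \eqref{eq:piece} and \eqref{eq:URP} give
\[
\abs{Rx}_k\le2^{-\alpha_nd}\abs x_{l(k)}.
\]
If $R$ is a summand of $K_d^-$, then \eqref{eq:piece} and \eqref{eq:LRP} give
\[
\abs{Rx}_k\le2^{-\beta_nd}\abs x_{l(k)}.
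\]
Thus, every member $R'$ of the set $\RR$ of Proposition~\ref{prop:criterion} that acts on a block $\XX_n$ with $n\ge k$ satisfies $\abs{R'x}_k\le\abs x_{l(k)}$. Only finitely many members act on the blocks with $n<k$. By \eqref{eq:equiv}, $\RR$ is equicontinuous. Hence so are the operators $M_n=M[L_n,\Omega_n,\eta_n]$.

\medskip\noindent\textbf{Step 3: the contradiction.}
By \eqref{eq:range}, along a suitable subsequence the limits
\[
\theta_k=\lim_n\frac{f_{k,n}(L_n)}{L_n},\qquad k\in\NN,
\]
exist and lie in $[0,4]$. The sequence $(\theta_k)$ is nondecreasing, so we can fix $k$ such that
\begin{equation}\label{eq:theta}
\theta_l-\theta_k<\frac13\log_2\frac{17}{16},\qquad l\in\NN.
\end{equation}
By Step~2 and \eqref{eq:equiv}, there are $l$ and $C$ such that $\abs{M_nx}_k\le C\abs x_l$ for all $n$ and all $x\in\XX_n$. Take the vector $x$ given by Lemma~\ref{lem:large}, which satisfies $\abs x_l=2^{f_{l,n}(L_n)}$. Applying \eqref{eq:average} to $M_nx$ and $A=\sigma_n$, we obtain
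\[
2^{L_n}\left(\frac{17}{16}\right)^{L_n/3}\le2^{L_n-f_{k,n}(L_n)}\abs{M_nx}_k\le C\,2^{L_n-f_{k,n}(L_n)+f_{l,n}(L_n)}.
\]
Taking logarithms, dividing by $L_n$ and passing to the limit contradicts \eqref{eq:theta}.
\end{proof}

Combining Theorem~\ref{thm:A} with Theorem~\ref{thm:known}(a) yields a characterization of nuclearity. Recall that two bases are \emph{quasi-equivalent} if they become equivalent after one of them is permuted and rescaled.

\begin{corollary}
For a Fr\'echet space $\XX$ with a basis, the following are equivalent.
\begin{enumerate}[label=(\roman*)]
\item $\XX$ is nuclear.
\item Every basis of $\XX$ is absolute.
\item Every basis of $\XX$ is unconditional.
\end{enumerate}
In particular, if $\XX$ has an unconditional basis to which all its bases are quasi-equivalent, then $\XX$ is nuclear.
\end{corollary}

\section{Quasi-Banach spaces with conditional bases}\label{sec:QB}\noindent
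Without local convexity, symmetry no longer implies the averaging inequality \eqref{eq:average}; see \cite{AAB2026} for recent work on averaging projections in this setting. We will see that, in a space without conditional bases, the fundamental function must behave in one of two ways. Either it has the upper regularity property, and then the averaging inequality is recovered, or the space embeds into $\ell_1$ via the basis. In the second case we use the difference system, as is done for $\ell_p$ in \cite{AABeW}.

\begin{lemma}\label{lem:ell1}
Let $(u_j)$ be a normalized $1$-symmetric basis of a quasi-Banach space, and put $\varphi(m)=\norm{\Ind_A}$ for $\abs A=m$. Suppose that there is $C\ge1$ such that
\begin{equation}\label{eq:dom}
\norm{\sum_{i=1}^r\frac{a_i}{\varphi(\abs{A_i})}\Ind_{A_i}}\le C\norm{\sum_{i=1}^ra_iu_i}
\end{equation}
for all scalars $(a_i)$ and all pairwise disjoint nonempty finite sets $(A_i)$. Then one of the following holds.
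\begin{enumerate}[label=(\roman*)]
\item $\sum_j\abs{u_j^*(x)}\le4C\norm x$ for all $x$.
\item There are $\gamma\in(0,1]$ and $C_1\ge1$ such that
\[
\varphi(m')\le C_1\left(\frac{m'}{m}\right)^{1-\gamma}\varphi(m),\qquad\sum_{j\in A}\abs{u_j^*(x)}\le C_1\frac m{\varphi(m)}\norm x
\]
whenever $m\le m'$ and $\abs A\le m$.
\end{enumerate}
\end{lemma}

\begin{proof}
Put $h(m)=\varphi(m)/m$. Suppose first that $\inf_mh(m)>0$. Let $a_1,\dots,a_r$ be positive numbers with sum one, and let $\delta=\min_ia_i$. We claim that there is an integer $N\ge1/\delta$ such that $h(m)\le2h(N)$ for all integers $m\in[\delta N,N]$. Otherwise, from each $N\ge1/\delta$ we could pass to an integer $m\in[\delta N,N)$ with $h(N)<h(m)/2$. Repeating this until we fall below $1/\delta$ takes a number of steps that tends to infinity with $N$. This would give $\lim_Nh(N)=0$, so the claim holds.

Choose disjoint sets $A_i$ with $\abs{A_i}=\lceil a_iN\rceil\le2a_iN$. Then $\varphi(\abs{A_i})\le4a_i\varphi(N)$ and $\sum_i\abs{A_i}\ge N$. So the left-hand side of \eqref{eq:dom} is at least $1/4$. By symmetry, homogeneity and density, (i) holds.

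Suppose now that $\inf_mh(m)=0$. Choose $b\ge2$ with $C\varphi(b)\le b/2$, and define $\gamma$ by $b^\gamma=2$. By \eqref{eq:dom},
\[
\varphi(bm)\le C\varphi(b)\varphi(m)\le b^{1-\gamma}\varphi(m),\qquad m\in\NN.
\]
Iterating, we obtain $\varphi(m')\le b(m'/m)^{1-\gamma}\varphi(m)$ for $m\le m'$. The $j$th largest coefficient of $x$ has modulus at most $\norm x/\varphi(j)$. Hence, if $\abs A\le m$,
\[
\sum_{j\in A}\abs{u_j^*(x)}\le\frac{b\norm x}{\varphi(m)}\sum_{j=1}^m\left(\frac mj\right)^{1-\gamma}\le\frac b\gamma\,\frac m{\varphi(m)}\norm x.
\]
So (ii) holds with $C_1=b/\gamma$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:B}]
Suppose that $\XX$ has a normalized basis $(u_j)$ and that all its bases are unconditional. By Lemma~\ref{lem:perm} with $\sigma_n=\{1,\dots,n\}$, the permutations of finite sets are uniformly bounded. After replacing the $p$-norm with $\sup_\pi\norm{\pi x}$, we may assume that the basis is $1$-symmetric. By Lemma~\ref{lem:sums}, the disjoint sums of elementary contractions are uniformly bounded. Applying this to the operators $u_{j_i}^*\otimes\Ind_{A_i}/\varphi(\abs{A_i})$, with distinct indices $j_i$ outside $\bigcup_iA_i$, gives \eqref{eq:dom}. We consider the two alternatives of Lemma~\ref{lem:ell1}.

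\medskip\noindent\textbf{Case 1: (i) holds.}
Put $d_j=u_j-u_{j-1}$, with $u_0=0$, and $d_j^*=\sum_{i\ge j}u_i^*$. This is a biorthogonal system with dense span, and the functionals $d_j^*$ are uniformly bounded. Its partial sums
\[
\sum_{j=1}^md_j^*(x)d_j=\sum_{j=1}^{m-1}u_j^*(x)u_j+d_m^*(x)u_m
\]
are uniformly bounded, so it is a basis. However,
\[
\norm{\sum_{j=1}^{2m}d_j}=1,\qquad\norm{\sum_{j=1}^md_{2j}}=\varphi(2m)\ge\frac m{2C}.
\]
Hence this basis is conditional, which is a contradiction.

\medskip\noindent\textbf{Case 2: (ii) holds.}
Pick $0<\eta\le1/2$ with $(1+\eta)2^{-\gamma}<1$, and put
\[
\rho=\max\{1-\eta,(1+\eta)2^{-\gamma}\}.
\]
Take pairwise disjoint sets $\sigma_n$ with $2^n$ elements, and put $\Omega_n=\{2,\dots,n\}$. An elementary matrix $R$ of type $(s',s)$ satisfies
\[
\norm R\le C_12^{s'-\max\{s',s\}}\frac{\varphi(2^s)}{\varphi(2^{s'})}.
\]
This is at most $C_1^22^{-\gamma(s-s')}$ if $s'\le s$, and at most $C_1$ if $s\le s'$. So the members of the set $\RR$ in Proposition~\ref{prop:criterion} have norm at most $C_1^2$. It follows that the operators $M_n=M[n,\Omega_n,\eta]$ are uniformly bounded. On the other hand, Lemma~\ref{lem:large} and (ii) give
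\[
2^n\left(1+\frac\eta2\right)^{n-1}\le C_1\frac{2^n}{\varphi(2^n)}\norm{M_n}\varphi(2^n)=C_12^n\norm{M_n},
\]
which is again a contradiction.

\medskip
Thus $\XX$ has a normalized conditional basis $(e_j)$. We obtain a continuum of them by the classical device of changing signs. Let $S_A$ now denote the coordinate projections of $(e_j)$. There are successive finite intervals $B_n$ and sets $A_n\subseteq B_n$ with $\norm{S_{A_n}}\ge n$. For $\Lambda\subseteq\NN$, change the sign of $e_j$ for every $j\in\bigcup_{n\in\Lambda}A_n$. This gives a normalized conditional basis.

Suppose that the bases associated with $\Lambda$ and $\Lambda'$ are equivalent. Then the sign multiplier $W$ that maps one onto the other is bounded, and
\[
S_{A_n}=\tfrac12(\Id-W)S_{B_n},\qquad n\in\Lambda\triangle\Lambda'.
\]
The projections $S_{B_n}$ are uniformly bounded, so $\Lambda\triangle\Lambda'$ is finite. Each equivalence class therefore contains only countably many of these bases, and there is a continuum of classes.
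\end{proof}

\begin{remark}
Theorems~\ref{thm:A} and~\ref{thm:B} leave out the complete metrizable locally $p$-convex spaces that are neither locally convex nor locally bounded. The results of Section~\ref{sec:rigid} hold for them with the same proofs. We do not know whether every such space with a basis has a conditional basis.
\end{remark}

\end{document}
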